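\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}

\title{Divergence exponents of $\CAT(0)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the real numbers $\alpha>1$ for which $r^\alpha$ is the lower relative divergence of the fundamental group of a compact nonpositively curved cube complex with respect to an infinite cyclic subgroup. They are the numbers $\alpha\geq2$ that satisfy a mild condition stated in terms of the class NP, and they include all algebraic numbers $\alpha\geq 2$. Each of them occurs for a square complex. When $\alpha\geq3$, the group can be chosen to have divergence $r^\alpha$ in the sense of Gersten. In particular, the divergence of a one-ended $\CAT(0)$ group need not be polynomial or exponential, which answers a question of Behrstock--Dru\c{t}u and Brady--Tran.
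\end{abstract}

\subjclass[2020]{20F65, 20F67}
\maketitle

\section{Introduction}

The divergence $Div(G)$ of a finitely generated group measures the length of detours around large balls. Gersten \cite{Ger} introduced it and found a $\CAT(0)$ group with quadratic divergence. Macura \cite{Mac} and Behrstock--Dru\c{t}u \cite{BD} found $\CAT(0)$ groups with polynomial divergence of every degree. Tran \cite{Tr15} defined the lower relative divergence $div(G,H)$ of a group with respect to a subgroup. Roughly, it is the length of a shortest path that stays at distance $r$ from $H$ while advancing a fixed multiple of $r$ along $H$. By \cite[Theorem 1.3]{Tr15}, every polynomial or exponential function is $div(G,H)$ for some $\CAT(0)$ group $G$ and infinite cyclic subgroup $H$.

Other functions have since been obtained in neighboring settings. Tran \cite{Tr16} realized $r^\alpha$, for every real $\alpha\geq2$, as the divergence of a Morse geodesic in a cocompact $\CAT(0)$ space, but the new geodesics are not periodic. Brady and Tran realized a dense set of exponents, and the functions $r^d\log r$, for finitely presented groups and their cyclic subgroups \cite{BT21}. They then did the same for finitely presented subgroups of $\CAT(0)$ groups \cite{BT22}. Their groups are not themselves $\CAT(0)$. Whether a $\CAT(0)$ group can have such a divergence is asked in \cite[Question 1.3]{BD} and \cite[Question 1.1]{BT22}.

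\subsection{Lower relative divergence}

We call a real number $\alpha$ \emph{certifiable} if there are a constant $C$ and a language $\cL$ in NP, consisting of pairs $(r,T)$ of positive integers written in unary, such that
\[
T\geq Cr^\alpha\ \Longrightarrow\ (r,T)\in\cL\ \Longrightarrow\ T\geq r^\alpha/C .
\]
If the first $m$ binary digits of $\alpha>0$ can be computed in time $2^{O(2^m)}$, then $\alpha$ is certifiable, because $\log_2\log_2 r$ digits determine $r^\alpha$ up to a bounded factor. Thus all positive algebraic numbers, as well as $e$ and $\pi$, are certifiable. Every certifiable number $\alpha>0$ is computable. Our main theorem identifies the exponents that occur for cube complexes.

\begin{thm}\label{i1}
For a real number $\alpha>1$ the following are equivalent.
\begin{enumerate}
\item $\alpha\geq2$ and $\alpha$ is certifiable.
\item The fundamental group $G$ of some compact nonpositively curved square complex has an infinite cyclic subgroup $H$ with $div(G,H)\sim r^\alpha$.
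\item The same holds for some compact nonpositively curved cube complex, of any dimension.
\end{enumerate}
\end{thm}

The construction is not limited to powers. In Definition~\ref{adm} we introduce \emph{admissible} functions. A non-decreasing function $\varphi\geq1$ is admissible, for instance, if $\varphi(r)/r^{1-\epsilon}$ is non-increasing for some $\epsilon>0$, if $\varphi$ grows faster than every power of $\log r$, and if $\varphi(r)$ can be computed up to a bounded factor in time polynomial in $\log r$.

\begin{thm}\label{i2}
Let $\varphi$ be admissible and let $d\geq2$ be an integer. There is a compact nonpositively curved square complex whose fundamental group $G$ has an infinite cyclic subgroup $H$ with $div(G,H)\sim r^d\varphi(r)$. If $d\geq3$, then in addition $G$ is one-ended and $Div(G)\sim r^d\varphi(r)$.
\end{thm}

For example, $r^{5/2}\log r$ and $r^2\exp\sqrt{\log r}$ are lower relative divergences of $\CAT(0)$ groups with respect to cyclic subgroups.

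\subsection{Upper divergence}

The next theorem answers the question of Behrstock--Dru\c{t}u and Brady--Tran.

\begin{thm}\label{i3}
For every certifiable $\alpha\geq3$ there is a compact nonpositively curved square complex whose fundamental group $G$ is one-ended and has $Div(G)\sim r^\alpha$.
\end{thm}

By \cite[Theorem 1.1]{Tr15}, the upper relative divergence of the $\CAT(0)$ group $G\times\ZZ$ with respect to $\ZZ$ is then $r^\alpha$ as well. We do not decide whether $Div(G)\sim r^\alpha$ is possible for a $\CAT(0)$ group when $2<\alpha<3$, and we do not obtain functions that are superpolynomial and subexponential.

\subsection{Overview}

Our groups are built from a finitely presented group $Q$ with an element $u$. A detour at distance $r$ from $H$ is made by carrying a path of length $r$, called a tail, in moves that each cost about $r$. These moves preserve an element of $Q$. As a result, after $n$ steps along the axis the foot of the tail has drifted to distance about $\abs{u^n}$ from it, and one more step takes about $\abs{u^n}^D$ moves, where $D$ is a parameter. The drift can be undone at any time at the price of about $r$ moves. The new functions come from the best balance between these two costs.

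Several ingredients are adapted from earlier work. The tower of HNN extensions is a variant of Macura's \cite{Mac}. The idea of feeding distortion into such a tower is due to Brady and Tran \cite{BT21,BT22}. We encode $Q$ in a product of free groups as Mihailova \cite{Mih} does, and the induction on hyperplanes follows Dani--Thomas \cite{DT} and Levcovitz \cite{Lev}. Theorem~\ref{i1} is an analogue of the results of Sapir--Birget--Rips \cite{SBR} on Dehn functions.

Section~\ref{prelim} collects definitions and facts about square complexes. In Section~\ref{dist} we produce the pairs $(Q,u)$. Section~\ref{groups} defines the groups, and Sections~\ref{upper} and~\ref{lower} bound their divergence from above and below. The three theorems above are proved in Section~\ref{exps}.

\section{Preliminaries}\label{prelim}

This section fixes the definitions of divergence and records two lemmas about hyperplanes. Throughout the paper, $C$ and $c$ denote positive constants that may change from line to line. We write $f\asymp g$ if $cg\leq f\leq Cg$ for large arguments.

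\subsection{Divergence}

We follow \cite{Tr15}. For functions, $f\preceq g$ means that $f(r)\leq g(Cr)+Cr$ for some $C$ and all large $r$. For families indexed by $\rho\in(0,1]$ and integers $n\geq2$, the relation $\{f^n_\rho\}\preceq\{g^n_\rho\}$ means that there are $L\in(0,1]$ and a positive integer $M$ with $f^n_{L\rho}\preceq g^{Mn}_\rho$ for all $\rho$ and $n$. A function is regarded as a constant family, and $\sim$ means domination in both directions.

\begin{defn}
Let $A$ be a subset of a geodesic space $X$, and let $d_r$ be the length metric on $\{x: d(x,A)\geq r\}$. Consider pairs $x,y$ at distance exactly $r$ from $A$ with $d_r(x,y)<\infty$. Let $\sigma^n_\rho(r)$ be the infimum of $d_{\rho r}(x,y)$ over such pairs with $d(x,y)\geq nr$. The family $\{\sigma^n_\rho\}$ is the \emph{lower relative divergence} $div(X,A)$. When $A$ is a point, let $\delta_\rho(r)$ be the supremum of $d_{\rho r}(x,y)$ over all such pairs. The family $\{\delta_\rho\}$ is the \emph{divergence} $Div(X)$.
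\end{defn}

Up to $\sim$, both are quasi-isometry invariants of the pair $(X,A)$ \cite[Section 4]{Tr15}. One defines $div(G,H)$ and $Div(G)$ using a Cayley graph.

\subsection{$\CAT(0)$ square complexes}

Let $X$ be a $\CAT(0)$ square complex. We use the graph metric on its $1$--skeleton. Paths are edge paths, and $B(p,s)$ is the closed ball. The following facts are standard \cite{Che,HW,Sag}.

\begin{itemize}
\item The distance between two vertices is the number of hyperplanes separating them.
\item A hyperplane $W$ is a tree. Its carrier $N(W)\cong W\times[0,1]$ is convex, and so are the two \emph{sides} $W\times\{0\}$ and $W\times\{1\}$. The hyperplanes that cross $W$ are pairwise disjoint.
\item Every vertex $x$ has a \emph{gate} $\pi x$ in a given convex subcomplex $Y$, which lies on a geodesic from $x$ to each vertex of $Y$. A hyperplane separates $x$ from $\pi x$ exactly when it separates $x$ from $Y$. It separates $\pi x$ from $\pi x'$ exactly when it crosses $Y$ and separates $x$ from $x'$.
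\item Finitely many pairwise intersecting convex subcomplexes have a common vertex. Any three vertices have a median. Two distinct edges at $p$ that begin geodesics from $p$ to the same vertex span a square.
\end{itemize}

\begin{defn}
Two distinct hyperplanes are \emph{separated} if at most one hyperplane crosses both. A hyperplane is \emph{$s$--close} to $p$ if its carrier meets $B(p,s)$. A path \emph{visits} $W$ if it meets $N(W)$. A path \emph{passes} a geodesic segment $I$ if every hyperplane dual to an edge of $I$ separates the endpoints of the path.
\end{defn}

\begin{lem}\label{cut}
\begin{enumerate}
\item A path that crosses $t+1$ given hyperplanes has $t$ non-overlapping subpaths, each visiting two of them.
\item Suppose that $\gamma$ passes a segment $I$ whose dual hyperplanes are pairwise disjoint. If $I_1,\dots,I_t$ are non-overlapping subsegments of $I$, then $\gamma$ has non-overlapping subpaths that pass $I_1,\dots,I_t$ respectively.
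\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut the path just before its first crossing of each hyperplane. In (2) the half-spaces are nested. So, after reversing $\gamma$ if necessary, its first crossings of the hyperplanes occur in the order given by $I$. For $I_i$, take the subpath from the first crossing of its first hyperplane to the first crossing of its last, including both crossing edges.
\end{proof}

\begin{lem}\label{descent}
Let $s\geq1$ be an integer, and let $W,W'$ be separated hyperplanes that are $s$--close to $p$. Let $\gamma$ visit both and avoid $B(p,8s)$. Then a subpath of $\gamma$ passes a segment of length $4s$ that lies in $B(p,8s)$ and in a side of $N(W)$.
\end{lem}

\begin{proof}
Take vertices $x\in N(W)$ and $x'\in N(W')$ on $\gamma$, and let $p_0$ be the gate of $p$ in $N(W)$. Since $d(p_0,x)>7s$, some geodesic from $p_0$ to $x$ begins with $7s$ edges in a side of $N(W)$. Their hyperplanes $V_1,\dots,V_{7s}$ are pairwise disjoint and separate $p$ from $x$.

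If $V_i$ also separates $p$ from $x'$, then it separates $p$ from $N(W')$, or it crosses $W'$, or it equals $W'$. So there are at most $s+2\leq3s$ such indices $i$, and they form an initial interval because the half-spaces are nested. Hence $V_{3s+1},\dots,V_{7s}$ separate $x$ from $x'$.
\end{proof}

\section{Distortion of cyclic subgroups}\label{dist}

Here we attach a function $\tau$ to an element of a group, and we show that every admissible function arises in this way.

Let $Q$ be a finitely generated group, $u$ a generator of infinite order, and $D\geq2$ an integer. Put
\[
\mu(n)=\max_{1\leq j\leq n}\abs{u^j}_Q,\qquad
\tau(r)=\min_{n\geq1}\Bigl(\mu(n)^D+\frac rn\Bigr).
\]
The function $\mu$ is non-decreasing, subadditive and unbounded. The function $\tau$ is non-decreasing, and $\tau(r)/r$ is non-increasing.

\begin{lem}\label{ns}
For a positive integer $s$, let $n=n(s)$ be the least positive integer with $n\mu(n)^D\geq s$. Then $n\leq s$, $n(s)\to\infty$, $n\mu(n)^D\leq 2^{D+1}s$, and $\tau(s)\asymp s/n$.
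\end{lem}

\begin{proof}
The first two claims are clear. The third is trivial if $n=1$, and otherwise follows from minimality, since $n\leq2(n-1)$ and $\mu(n)\leq2\mu(n-1)$. It gives $\tau(s)\leq Cs/n$. Conversely, $s/n'\geq s/n$ when $n'\leq n$, and $\mu(n')^D\geq s/n$ when $n'\geq n$.
\end{proof}

\begin{defn}\label{adm}
A function $\varphi\colon[1,\infty)\to[1,\infty)$ is \emph{admissible} if it satisfies the following conditions.
\begin{itemize}
\item[(A1)] It is non-decreasing, and $\varphi(r)/r^{1-\epsilon}$ is non-increasing for some $\epsilon>0$.
\item[(A2)] For every $\delta>0$ there are a constant $C_0\geq1$ and a nondeterministic Turing machine, whose inputs are pairs $(r,T)$ of positive integers in binary, with two properties. If it accepts $(r,T)$, then $\varphi(r)\leq C_0T$. If $\varphi(r)\leq T$, then $\log r\leq C_0T^\delta$ and it accepts $(r,T)$ within $C_0T^\delta$ steps.
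\end{itemize}
\end{defn}

\begin{prop}\label{Q}
Let $\varphi$ be admissible, and let $D\geq\max\{2,2/\epsilon\}$ be an integer. There are a finitely presented group $Q$ with Dehn function $O(m^{50})$ and a generator $u$ of infinite order such that $\tau\asymp\varphi$.
\end{prop}

It matters that the exponent $50$ does not depend on $D$. The proof uses a central extension of the kind introduced by Hall \cite{Hall}, in the spirit of Ol'shanskii's work on prescribed distortion \cite{Ols}, together with the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{BORS}}]\label{bors}
Suppose that the word problem of a finitely generated group is solvable by a nondeterministic Turing machine in time at most $T(m)$, where $T^4$ is superadditive. Then the group embeds quasi-isometrically in a finitely presented group with an isoperimetric function equivalent to $m^2T(m^2)^4$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{Q}]
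Take the machine of (A2) for $\delta=1/(2D)$. Since (A2) holds for every $\delta$, we may assume that it has one tape. Let $F$ be the free group on $a,b$. A \emph{code} is a positive word $w\in F$ that lists, in a fixed format, a positive integer $m$ in unary, positive integers $r,n$ in binary with $nm^{D+2}\leq r$, and the table of an accepting computation on the input $(r,m^D)$. Put $\nu(w)=n$ for such a code, and $\nu(w)=1$ for every other $w\in F$. Then $\nu(w)$ can be computed in time $O(\abs w^3)$.

Define a bilinear form on $\ZZ[F]$ by $\langle p,p'\rangle=\nu(p^{-1}p')$ for $p,p'\in F$. Let $E$ be the group $\ZZ[F]\times\ZZ[F]\times\ZZ$ with product
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+\langle x,y'\rangle).
\]
The group $F$ acts on $E$ by left multiplication in the first two coordinates. The group $Q_0=E\rtimes F$ is generated by $a$, $b$, $\xi=(1,0,0)$, $\eta=(0,1,0)$ and $u=(0,0,1)$, and
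\begin{equation}\label{comm}
[\xi^i,\,w\eta^jw^{-1}]=u^{ij\nu(w)}\qquad(w\in F).
\end{equation}

Multiply out a word of length $l$ in these generators. The central coordinate is the exponent sum of $u$ plus one term $\pm\nu(w)$ for each occurrence of $\xi^{\pm1}$ that precedes an occurrence of $\eta^{\pm1}$. Here $w$ is the product of the letters $a^{\pm1},b^{\pm1}$ between the two occurrences. Hence the word problem of $Q_0$ is solvable in time $O(l^6)$, and
\begin{equation}\label{len}
n\leq2l^2\max_{\abs w\leq l}\nu(w)\qquad\text{if }\abs{u^n}_{Q_0}=l.
\end{equation}
Theorem~\ref{bors} embeds $Q_0$ quasi-isometrically in a finitely presented group $Q$ with Dehn function $O(m^{50})$. We include $u$ among the generators of $Q$. It suffices to compare $\tau(r)$ and $\varphi(r)$ for integers $r$.

We first show that $\tau(r)\leq C\varphi(r)$. Let $m=\lceil\varphi(r)^{1/D}\rceil$ and $1\leq j\leq r/m^D$. Write $j=nm^2+im+i'$ with $0\leq i,i'<m$. The input $(r,m^D)$ has length $O(m^{1/2})$ and is accepted in $O(m^{1/2})$ steps. So if $n\geq1$, there is a code $w$ of length $O(m)$ with $\nu(w)=n$. Applying \eqref{comm} to $w$ and to the empty word gives $\abs{u^j}_Q\leq Cm$. Thus $\mu(\lceil r/m^D\rceil)\leq Cm$, and $\tau(r)\leq Cm^D\leq C\varphi(r)$.

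For the reverse inequality, fix $n\geq 1$ and let $l=\abs{u^n}_{Q_0}\leq C\mu(n)$. If $C_0l^D\geq\varphi(r)$, then $\mu(n)^D\geq c\varphi(r)$. Suppose that $C_0l^D<\varphi(r)$. The function $\psi(x)=x/\varphi(x)^{1+2/D}$ is non-decreasing by (A1), because $(1-\epsilon)(1+2/D)\leq1$. A code of length at most $l$ that lists $m',r',n'$ has $\varphi(r')\leq C_0m'^D<\varphi(r)$. So $r'<r$ and
\[
n'\leq r'/m'^{D+2}\leq C\psi(r')\leq C\psi(r).
\]
Also $1\leq C\psi(r)$. By \eqref{len}, $n\leq C\varphi(r)^{2/D}\psi(r)=Cr/\varphi(r)$. In both cases $\mu(n)^D+r/n\geq c\varphi(r)$.
\end{proof}

\section{A family of $\CAT(0)$ groups}\label{groups}

We now define the groups and state the theorem that computes their divergence. Fix the following data until the end of Section~\ref{lower}:
\begin{itemize}
\item a finite presentation $Q=\langle\cA\mid\mathcal R\rangle$ with Dehn function $O(m^\kappa)$, where $\kappa\geq1$, and an integer $\ell\geq2$ that bounds the lengths of the relators;
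\item a generator $u\in\cA$ of infinite order;
\item integers $D\geq2\kappa$ and $k\geq0$. We put $J=D+1+k$.
\end{itemize}
A \emph{signed letter} is a letter or its inverse.

\subsection{Graded letters}

Let $\cA_j=\cA$ for $j\leq D$ and $\cA_j=\{u\}$ for $j>D$. A \emph{packet of level $j$} is a copy $P=\{a_P:a\in\cA_j\}$ of $\cA_j$. We write $w_P$ for the copy of a word $w$.

Start with one packet of level $J$, and call its letter $h$. Working downwards, create a new packet $P(z)$ of level $j-1$ for every signed letter $z$ of level $j\geq2$. Finally, add one packet $P_0$ of level $0$. We also single out one packet $P_1$ of level $1$. The letters of all these packets are called \emph{graded}. We impose the relations
\begin{align}
a_{P(z)}\,z&=z\,a_{P(z^{-1})} &&\text{for $z$ of level $j\geq2$ and $a\in\cA_{j-1}$},\tag{R1}\\
zz'&=z'z &&\text{for letters $z$ of level $0$ and $z'$ of level $1$}.\tag{R2}
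\end{align}

Let $S$ be the set of signed letters of level at most $D+1$. Let $K$ be the group presented by these letters and the relations among them. It acts on the set $Q$ by
\[
a_P\cdot\omega=\begin{cases}a\omega&\text{if $P$ has odd level},\\ \omega a^{-1}&\text{if $P$ has even level}.\end{cases}
\]
The relations hold because left and right multiplications commute. Each element of $S$ changes $\abs\omega_Q$ by at most $1$.

\subsection{Tail letters}

Let $\Omega=\{q\in Q:\abs q_Q\leq\ell\}$. For each $q\in\Omega$ we introduce \emph{tail letters of index $q$}: one letter $v_q$, and one letter $y_{z,q}$ for each $z\in S$ with $z^{-1}\cdot q\in\Omega$. We impose the relations
\begin{align}
y_{z,q}\,z&=z\,y_{z^{-1},\,z^{-1}\cdot q},\tag{R3}\\
v_q\,y_{z,q}&=y_{z,q}\,v_q.\tag{R4}
\end{align}
In (R1) and (R3) every relation appears twice, once for $z$ and once for $z^{-1}$, and we keep one copy.

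\begin{defn}
Let $G$ be the group generated by all graded and tail letters subject to (R1)--(R4), and let $H=\langle h\rangle$.
\end{defn}

The presentation complex is a square complex with one vertex. The vertices of its link are the signed letters. The edges of the link join
\begin{itemize}
\item each $z$ of level at least $2$ to every signed letter of $P(z)$;
\item each signed letter of level $0$ to each signed letter of level $1$;
\item each $y_{z,q}^{\pm1}$ to $z$, to $v_q$ and to $v_q^{-1}$.
\end{itemize}
This graph is simplicial. It has no triangles: adjacent graded letters have consecutive levels, the three neighbors of $y_{z,q}^{\pm1}$ are pairwise non-adjacent, and all neighbors of $v_q^{\pm1}$ are of the form $y_{z,q}^{\pm1}$.

So the universal cover $X$ is a $\CAT(0)$ square complex \cite[Chapter II.5]{BH}, and its $1$--skeleton is the Cayley graph of $G$. The letters in $S$ span a full subgraph of the link, so the Cayley complex $Y$ of $K$ is a convex subcomplex of $X$. For the same reason the line through $1$ labeled by $h$ is convex. We call it the \emph{axis}. An edge opposite to a graded edge in a square is graded of the same level, so we may speak of the level of a hyperplane dual to a graded edge.

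\begin{thm}\label{main}
Let $f(r)=r^{k+2}\tau(r)$. Then $div(G,H)\sim f$. If $k\geq1$, then $G$ is one-ended and $Div(G)\sim f$.
\end{thm}

Note that $f(r)/r$ is non-decreasing and $f(2r)\leq Cf(r)$. So constant factors, in the argument or in the value, do not change the class of $f$.

\begin{exmp}
For $Q=\ZZ$ we have $\mu(n)=n$ and $\tau(r)\asymp r^{D/(D+1)}$. Taking $D=2$ and $k=1$ gives a $\CAT(0)$ group with divergence $r^{11/3}$. This example does not use Theorem~\ref{bors}.
\end{exmp}

\section{Upper bounds on divergence}\label{upper}

The goal of this section is to construct short detours.

\begin{prop}\label{up}
For $div(G,H)=\{\sigma^n_\rho\}$ we have $\sigma^n_\rho(r)\leq Cnf(r)$ for $r\geq1$. If $k\geq1$ and $r$ is large, then any two points at distance $r$ from $1$ are joined outside $B(1,r/4)$ by a path of length at most $Cf(r)$.
\end{prop}

We prepare the proof with four lemmas. Let $\chi_j,\chi_y,\chi_v\colon G\to\ZZ$ be the exponent sums in the letters of level $j$, in the letters $y_{z,q}$, and in the letters $v_q$. Put
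\[
\norm x_j=\abs{\chi_v(x)}+\abs{\chi_y(x)}+\sum_{i<j}\abs{\chi_i(x)}\qquad(0\leq j\leq J+1).
\]
This quantity is unchanged when $x$ is multiplied on the left by a letter of level at least $j$. Also $\norm x_J\leq d(x,H)$ and $\norm x_{J+1}\leq d(x,1)$.

Fix a positive integer $N$; constants will not depend on it. A path is \emph{$j$--high} if $\norm x_j\geq N$ at all its vertices. A $j$--high path is also $(j+1)$--high. We write $v$ for the letter $v_q$ whose index is the identity of $Q$.

\begin{lem}\label{carry}
Let $p\in K$, $q\in\Omega$ and $z_1,\dots,z_t\in S$. Suppose that every $q_i=(z_1\cdots z_i)^{-1}\cdot q$ lies in $\Omega$. Then a $0$--high path of length $(4N+1)t$ joins $pv_q^N$ to $pz_1\cdots z_tv_{q_t}^N$.
\end{lem}

\begin{proof}
It is enough to treat $t=1$. Write $z=z_1$, $y=y_{z,q}$ and $y'=y_{z^{-1},q_1}$. By (R3) and (R4) we can travel in straight segments through
\[
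pv_q^N,\quad pv_q^Ny^N,\quad py^N,\quad py^Nz=pzy'^N,\quad pzy'^Nv_{q_1}^N,\quad pzv_{q_1}^N.\qedhere
\]
\end{proof}

A \emph{move} is right multiplication by a word of length at most $\ell$ in $S$ that fixes $1\in Q$. Moves are reversible, commute with left multiplication by $K$, and preserve $p\cdot1$. If $a$ is a signed letter and $P,P'$ have levels of opposite parity, both at most $D+1$, then $a_Pa_{P'}$ is a move. By Lemma~\ref{carry}, if $p'$ is obtained from $p\in K$ by $t$ moves, then a $0$--high path of length at most $CNt$ joins $pv^N$ to $p'v^N$.

For a packet $P$ of level at most $D$, let $[w]_P$ be $w_P$ if the level is odd and $(w^{-1})_P$ if it is even. Then $[w]_P\cdot1=w$ in $Q$.

\begin{lem}\label{transfer}
Let $m\geq1$, and let $w,w'$ be words of length at most $m$ in $\cA^{\pm1}$.
\begin{enumerate}
\item If $P$ has level $j$ with $1\leq j\leq D$, then at most $Cm^j$ moves take $[w]_P$ to $[w]_{P_0}$.
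\item If $w=w'$ in $Q$, then at most $Cm^D$ moves take $w_{P_1}$ to $w'_{P_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use induction on $j$. If $j=1$, then $P$ commutes with $P_0$. The move $a_P^{-1}a_{P_0}^{-1}$ takes $(w_1a)_P[w_2]_{P_0}$ to $(w_1)_P[aw_2]_{P_0}$, so $m$ moves suffice.

Let $j\geq2$. Write $[w]_P=z_1\cdots z_t$ with $z_i=(a_i)_P$, and put $b_i=(a_{i+1}\cdots a_t)^{-1}$. By (R1), the move $z_i^{-1}(a_i^{-1})_{P(z_i)}$ takes
\[
z_1\cdots z_i\,(b_i)_{P(z_i^{-1})}\qquad\text{to}\qquad z_1\cdots z_{i-1}\,(b_{i-1})_{P(z_i)}.
\]
If $i\geq2$, the induction hypothesis, applied twice, lets us replace the packet $P(z_i)$ by $P(z_{i-1}^{-1})$ in the last factor using $Cm^{j-1}$ moves. Doing this for $i=t,\dots,1$ takes $[w]_P$ to $(b_0)_{P(z_1)}=[w]_{P(z_1)}$. One more application of the induction hypothesis finishes the proof.

(2) The word $w^{-1}w'$ is freely equal to a product of $O(m^\kappa)$ conjugates $bRb^{-1}$ with $R\in\mathcal R^{\pm1}$. Choosing the conjugators along a van Kampen diagram gives $\abs b=O(m^\kappa)$. Put $\hat b=b_{P_1}b_{P_0}$, which is a product of $\abs b$ moves $a_{P_1}a_{P_0}$. Then $(bRb^{-1})_{P_1}=\hat bR_{P_1}\hat b^{-1}$, and $R_{P_1}$ is a move. So $O(m^{2\kappa})$ moves suffice.
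\end{proof}

\begin{lem}\label{reset}
For every word $w$ in $\cA^{\pm1}$, a $1$--high path of length at most $C(N^2+\abs w)$ joins $w_{P_1}v^N$ to $v^N$.
\end{lem}

\begin{proof}
Let $b=(u_{P_1}u_{P_0})^N$, a product of $N$ moves. We can join $w_{P_1}v^N$ to $w_{P_1}bv^N$, and $bv^N$ to $v^N$, by $0$--high paths of length at most $CN^2$. Between them, go down to $w_{P_1}b$, follow the word $(u^{-N}w^{-1}u^N)_{P_1}$ to $b$, and go up to $bv^N$. On this middle part $\chi_0=N$.
\end{proof}

\begin{lem}\label{run}
Let $z$ be a signed letter of level $j\geq D+1$. Then a $j$--high path of length at most $CN^{j-D+1}\tau(N)$ joins $v^N$ to $z^Nv^N$. If $j\geq D+2$, a $j$--high path of length at most $CN^{j-D}\tau(N)$ joins $v^N$ to $zv^N$.
\end{lem}

\begin{proof}
First let $j=D+1$, so that $z$ is a copy of $u^{\theta}$ with $\theta=\pm1$. Put $n=n(N)$ and $m=\mu(n)$. For $0\leq i\leq n$, let $w_i$ be a shortest word for $z^{-i}\cdot1\in\{u^i,u^{-i}\}$. Then $\abs{w_i}\leq m$.

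We claim that $Cm^D$ moves take $(w_i)_{P_1}$ to $z(w_{i+1})_{P_1}$ for $i<n$. By Lemma~\ref{transfer}(1) we can reach $[w_i]_{P(z)}$. By (R1), the move $z(u^\theta)_{P(z^{-1})}$ takes this element to $z[w']_{P(z^{-1})}$, where $\abs{w'}\leq m+1$. Moves preserve the image of $1$, so $w'=z^{-1}\cdot w_i=w_{i+1}$ in $Q$. The two parts of Lemma~\ref{transfer} now prove the claim.

So for $i\leq n$ we can pass from $1$ to $z^i(w_i)_{P_1}$ in $Cnm^D\leq CN$ moves. Applying the $z^i$--translate of Lemma~\ref{reset}, we obtain a $1$--high path from $v^N$ to $z^iv^N$ of length at most $CN^2$. At most $2N/n$ translates of such paths lead from $v^N$ to $z^Nv^N$. Their total length is at most $CN^3/n\leq CN^2\tau(N)$ by Lemma~\ref{ns}.

Now let $j\geq D+2$, and let $a$ and $a'$ be the letters of $P(z)$ and $P(z^{-1})$. By induction we can go from $v^N$ to $a^Nv^N$ and then down to $a^N$, along a $j$--high path of length at most $CN^{j-D}\tau(N)$. Cross one edge to $a^Nz=za'^N$. Then follow the $z$--translate of the corresponding path for $a'$ backwards to $zv^N$. This proves the second statement, and $N$ translates of this path prove the first.
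\end{proof}

\begin{proof}[Proof of Proposition~\ref{up}]
Let $N=\lceil r\rceil$. By Lemma~\ref{run} with $z=h$, a $J$--high path of length at most $Cnf(N)$ joins $v^N$ to $h^{nN}v^N$. Extend both ends down their $v$--lines to the points at distance $r$ from $H$. The homomorphism $\chi_J$ shows that the new endpoints are at least $nr$ apart. This proves the first statement.

For the second we use a comb, as in \cite{BT21}. Let $k\geq1$. Call two vertices \emph{linked} if a path of length at most $CN^{k+1}\tau(N)$ joins them outside $B(1,N-C)$. We claim that $v^N$ is linked to $zv^N$ for every signed letter $z$.
\begin{itemize}
\item If $z$ has level at least $D+2$, this is Lemma~\ref{run}.
\item If $z\in S$, then one move takes $z$ to a signed letter of $P_1$, and Lemma~\ref{reset} applies. It follows that $v^N$ is linked to $pv^N$ for each fixed $p\in K$.
\item Let $z$ be a signed tail letter of index $q$, and let $w$ be a shortest word for $q$. Lemma~\ref{carry} links $v_q^N$ to $w_{P_1}v^N$, and hence to $v^N$. So $zv_q^N$ is linked to $zv^N$. Finally, $v_q^N$ is adjacent to $v_q^Nz=zv_q^N$.
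\end{itemize}
Also $v^{-N}$ is linked to $v^N$, by way of $v^{-N}y^N$ and $v^Ny^N$ for a letter $y$ commuting with $v$.

Let $x$ be a vertex with $t=d(1,x)\in[r-1,r+1]$, and take $N=\lceil3r\rceil$. One of the two $v$--rays from $x$ stays at distance at least $t/2$ from $1$. Otherwise two points of the geodesic $x\langle v\rangle$ would be both more than $t$ and less than $t$ apart. Follow this ray to $xv^{\pm N}$, and pass to $xv^N$ if necessary. Then apply the claim along a geodesic from $x$ to $1$ to reach $v^N$. For large $r$ the resulting path avoids $B(1,r/4)$ and has length at most $Cr^{k+2}\tau(r)$.
\end{proof}

\section{Lower bounds on divergence}\label{lower}

We now show that the detours of the previous section cannot be shortened by more than a constant factor. In this section $s$ is a positive integer.

\begin{prop}\label{low}
There are $C,c>0$ such that the following holds for large $s$. If a path passes a segment of the axis of length $4s$ and avoids the ball of radius $Cs$ about an endpoint of that segment, then its length is at least $cf(s)$.
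\end{prop}

\subsection{Separated hyperplanes}

\begin{lem}\label{sep}
Let $W$ be a hyperplane of $Y$ of level $j\geq3$, or a hyperplane of $X$ of level $j\geq D+2$. The following hold in $Y$ or in $X$, respectively.
\begin{enumerate}
\item Each edge in a side of $N(W)$ has level $j-1$ or $j+1$. No two such edges of level $j+1$ are adjacent, and adjacent edges of level $j-1$ have labels in the same packet.
\item Any two hyperplanes that cross $W$ are separated.
\item $W$ is separated from every other hyperplane.
\end{enumerate}
\end{lem}

\begin{proof}
In the relevant link, the neighbors of a signed letter $z$ of level $j$ are the signed letters of $P(z)$ and at most one signed letter of level $j+1$. This gives (1).

For (2), note first that two distinct signed letters of level at least $2$ have at most one common neighbor. Indeed, a signed tail letter has at most one graded neighbor, and the signed letters of level at least $1$ span a forest.

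Let $V,V'$ cross $W$. They are dual to two edges in a side of $N(W)$. A hyperplane that crosses $V$ and $V'$ also crosses the hyperplanes dual to the edges in between. So we may assume that the two edges are adjacent. Then $Z=N(V)\cap N(V')$ is non-empty and convex, and every hyperplane that crosses both $V$ and $V'$ crosses $Z$.

Since $V$ and $V'$ are disjoint, an edge of $Z$ is dual to neither. At each of its endpoints it therefore spans a square with the edge dual to $V$ and with the edge dual to $V'$. These two edges have level at least $2$. So each vertex of $Z$ lies on at most one edge of $Z$, and $Z$ has at most one edge. This proves (2).

If two hyperplanes crossed both $W$ and another hyperplane, they would contradict (2). This proves (3).
\end{proof}

\begin{lem}\label{guard}
There are $c,m_0>0$ with the following property. Let $g$ be a signed letter of level $D+1$, let $p\in K$, and let $m\geq m_0$. If a path in $Y$ passes the segment $[pg^{-1},pg]$ and stays at distance at least $m$ from $p$, then it contains at least $cm^D$ distinct edges.
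\end{lem}

\begin{proof}
We prove the following by induction on $j=2,\dots,D+1$. \emph{If a path in $Y$ visits two separated hyperplanes of level $j$ that are $s$--close to $p$, and avoids $B(p,8^{j-1}s)$, then its length is at least $s^{j-1}$.}

By Lemma~\ref{descent}, the path crosses all the hyperplanes dual to a segment of length $4s$ lying in $B(p,8s)$ and in a side of one of the two carriers. This settles $j=2$. For $j\geq3$, Lemma~\ref{sep} shows that at least $2s$ of these hyperplanes have level $j-1$ and that they are pairwise separated. They are $8s$--close to $p$. By Lemma~\ref{cut}(1) and induction, the path has $s$ non-overlapping subpaths of length at least $(8s)^{j-2}$ each. This completes the induction.

In the situation of the lemma, replace the path by an embedded path in its image with the same endpoints. It crosses the two hyperplanes dual to $[pg^{-1},pg]$, which are separated by Lemma~\ref{sep}(3). Apply the statement with $j=D+1$ and $s=\lfloor(m-1)/8^D\rfloor$.
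\end{proof}

\begin{lem}\label{quad}
Suppose that a path in $X$ visits a hyperplane of level at least $D+2$ and one other hyperplane, both $s$--close to $p$. If it avoids $B(p,64s)$, then its length is at least $s^2$.
\end{lem}

\begin{proof}
By Lemmas~\ref{sep} and~\ref{descent}, the path crosses $4s$ pairwise separated hyperplanes that are $8s$--close to $p$. So it has $4s-1$ non-overlapping subpaths, each visiting two of them. By Lemma~\ref{descent} again, each has length at least $32s$.
\end{proof}

\subsection{The cost of one run}

The next lemma is the main step. It says that $n(s)$ steps along a letter of level $D+1$ cost as much as the path of Lemma~\ref{reset}.

\begin{lem}\label{block}
Let $s$ be large and $n=n(s)$. Let $I$ be a segment that starts at $p$ and is labeled by $g^{2n+1}$, where $g$ is a signed letter of level $D+1$. If a path $\gamma$ in $X$ passes $I$ and avoids $B(p,130s)$, then $\abs\gamma\geq cs^2$.
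\end{lem}

\begin{proof}
By Lemma~\ref{quad}, we may assume that $\gamma$ crosses no hyperplane of level at least $D+2$ that is $2s$--close to $p$. If $k\geq1$, then $I$ lies in a side of the carrier of a hyperplane $T$ of level $D+2$, and $\gamma$ does not cross $T$. Replacing $I$ by the parallel segment in the other side if necessary, we may assume that $T$ does not separate $I$ from $\gamma$. Translate so that $I$ starts at $1$; then $I\subset Y$. Now $\gamma$ avoids $B(1,2s)$ and crosses no hyperplane of level at least $D+2$ that is $s$--close to $1$.

Let $\pi$ be the gate map to $Y$. Call a vertex $x$ of $\gamma$ \emph{low} if $d(1,\pi x)\leq s$. A low vertex satisfies $d(x,\pi x)>s$.

\smallskip
\emph{Step 1: if $x$ is low, then all geodesics from $\pi x$ to $x$ begin with signed tail letters of one and the same index $q(x)$.}

The first edge of such a geodesic is not in $Y$. Suppose that it has level at least $D+2$, and let $U$ be its hyperplane. Then $U$ is $s$--close to $1$ and separates $x$ from $Y$. So it separates all of $\gamma$ from $I$. Every hyperplane dual to $I$ is crossed by both $I$ and $\gamma$, and hence crosses $U$. These hyperplanes also cross $T$, so $U=T$ by Lemma~\ref{sep}(2). This contradicts the choice of $I$.

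Thus the first edge is labeled by a signed tail letter. Two distinct first edges span a square, so they have the same index.

\smallskip
\emph{Step 2: the element $\omega(x)=\pi x\cdot q(x)\in Q$ is the same for consecutive low vertices $x,x'$ of $\gamma$.}

If $\pi x=\pi x'$, then a geodesic from this vertex to one of $x,x'$ extends to a geodesic to the other. So $q(x)=q(x')$.

Otherwise $\pi x'=(\pi x)z$ with $z\in S$, and the edges $[x,x']$ and $[\pi x,\pi x']$ are dual to the same hyperplane $V$. The vertices $x$ and $\pi x$ lie in one side of $N(V)$, which is a convex tree. So the geodesic from $\pi x$ to $x$ is unique and lies in that side. Its first edge spans a square with $z$, so its label is $y_{z,q(x)}^{\pm1}$. By (R3), the parallel geodesic from $\pi x'$ to $x'$ begins with a letter of index $z^{-1}\cdot q(x)$. Hence $\omega(x')=(\pi x)z\cdot(z^{-1}\cdot q(x))=\omega(x)$.

\smallskip
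\emph{Step 3: if a subpath $\beta$ of $\gamma$ has only low vertices and $\pi(\beta)$ contains $t$ distinct edges, then $\abs\beta\geq2s(t-1)$.}

List in order the edges of $\beta$ that $\pi$ does not collapse. At least $t-1$ times, two successive edges of the list have distinct images. For such a pair, let $x$ be the end of the first edge and $x'$ the start of the second. Then $\pi x=\pi x'=:p'$. The two image edges, read from $p'$, have distinct labels $z$ and $z'$. As we saw in Step~2, the unique geodesics from $p'$ to $x$ and to $x'$ begin with $y_{z,q(x)}^{\pm1}$ and $y_{z',q(x')}^{\pm1}$. These edges are distinct, so $p'$ is the median of $p',x,x'$. Therefore $d(x,x')=d(x,p')+d(p',x')>2s$, which proves Step~3.

\smallskip
We finish by considering three cases.

Case 1: $\pi(\gamma)$ avoids $B(1,s/2)$. This path passes the first two edges of $I$. By Lemma~\ref{guard}, $\abs\gamma\geq\abs{\pi(\gamma)}\geq cs^D\geq cs^2$.

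Case 2: $\pi(\gamma)$ meets $B(1,s/2)$, and some vertex of $\gamma$ is not low. Then a subpath with only low vertices projects to a path from $B(1,s/2)$ to the sphere of radius $s$. By Step~3, $\abs\gamma\geq2s(s/2-1)$.

Case 3: every vertex of $\gamma$ is low. By Step~2, $\omega(x)$ has a constant value $\omega$. Put $m_i=\abs{g^{-i}\cdot\omega}_Q$. Since $g^{-i}\cdot\omega=(g^{-i}\pi x)\cdot q(x)$, every vertex $x$ of $\gamma$ satisfies
\[
d(g^i,\pi x)\geq m_i-\ell .
\]
Choose $1\leq j\leq n$ with $\abs{u^j}_Q=\mu(n)$. The letter $g$ acts by left or right multiplication by $u^{\pm1}$, so $m_i+m_{i+j}\geq\mu(n)$ for all $i$. Using this for $i=1,\dots,n$, we find at least $n/2$ indices $i\in[1,2n]$ with $m_i\geq\mu(n)/2$. At least $n/4$ of them have the same parity, and for these the segments $[g^{i-1},g^{i+1}]$ do not overlap.

By Lemma~\ref{cut}(2), non-overlapping subpaths $\gamma_i$ of $\gamma$ pass these segments, and so do their projections. Since $s$ is large, so is $\mu(n)$. By Lemma~\ref{guard}, each $\pi(\gamma_i)$ contains at least $c\mu(n)^D$ distinct edges. Step~3 now gives
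\[
\abs\gamma\geq c\,n\,s\,\mu(n)^D\geq cs^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{low}]
For $D+1\leq j<J$, a \emph{$j$--segment} is a geodesic in a side of the carrier of a hyperplane of $X$ of level $j+1$. A \emph{$J$--segment} is a segment of the axis. In both cases the dual hyperplanes are pairwise disjoint. We prove the following for large $s$ by induction on $j$; the case $j=J$ is the proposition.

\emph{Let $I\subset B(p,8s)$ be a $j$--segment of length $4s$. If $\gamma$ passes $I$ and avoids $B(p,8^{j-D+2}s)$, then $\abs\gamma\geq cs^{j-D+1}\tau(s)$.}

Let $j=D+1$ and $n=n(s)\leq s$. The segment $I$ contains at least $s/(2n)$ non-overlapping subsegments of length $2n+1$. By Lemma~\ref{cut}(2) they are passed by non-overlapping subpaths of $\gamma$, all avoiding $B(p,512s)$. By Lemma~\ref{sep}(1), each subsegment either is labeled by a power of one letter of level $D+1$ or contains an edge of level $D+3$. In the first case we apply Lemma~\ref{block}, and in the second we apply Lemma~\ref{quad} at scale $8s$. Each subpath thus has length at least $cs^2$, and $\abs\gamma\geq cs^3/n\geq cs^2\tau(s)$ by Lemma~\ref{ns}.

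Let $j\geq D+2$. At least $2s$ edges of $I$ have level $j$. Their hyperplanes are $8s$--close to $p$, and they are pairwise separated by Lemma~\ref{sep}(3). So $\gamma$ has $2s-1$ non-overlapping subpaths, each visiting two of them. By Lemma~\ref{descent}, each of these contains a subpath that passes a $(j-1)$--segment of length $32s$ in $B(p,64s)$. The induction hypothesis at scale $8s$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{up} gives $div(G,H)\preceq f$. For $k\geq1$ it also shows that $G$ is one-ended and that $Div(G)\preceq f$.

Fix $\rho$, let $r$ be large, and put $s=\lfloor\rho r/(2C)\rfloor$, where $C\geq4$ is the constant of Proposition~\ref{low}. Let $x,y$ be at distance $r$ from $H$ with $d(x,y)\geq4r$. Consider a path from $x$ to $y$ that stays at distance at least $\rho r$ from $H$. After a bounded change it is an edge path, and the gates of its endpoints on the axis are at least $r$ apart. So it passes a segment of the axis of length $4s$, and its length is at least $cf(s)$. Thus $f\preceq\sigma^{2n}_\rho$ for all $n\geq2$, and $div(G,H)\sim f$.

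For $Div(G)$, take the two points of the axis at distance $r$ from $1$, and let $N=\lceil r\rceil$. They are joined outside the open ball of radius $r$: go out to $h^{\pm N}$, then up to $h^{\pm N}v^N$, and apply Lemma~\ref{run}. Any path that joins them outside the open ball of radius $\rho r$ passes $[1,h^{4s}]$. So it has length at least $cf(s)$, and $f\preceq\delta_\rho$.
\end{proof}

\section{Divergence exponents of cubical groups}\label{exps}

In this last section we deduce the theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{i2}]
Choose an integer $D\geq\max\{100,2/\epsilon\}$, and take $Q$ and $u$ from Proposition~\ref{Q}. Apply Theorem~\ref{main} with $\kappa=50$ and $k=d-2$.
\end{proof}

\begin{lem}\label{power}
Let $\alpha=d+\beta$ be certifiable, where $d\geq2$ is an integer and $0<\beta<1$. Then $r^\beta$ is admissible.
\end{lem}

\begin{proof}
Condition (A1) is clear. Let $\cL$ and an integer $C_1\geq1$ be as in the definition of a certifiable number. Suppose that $\cL$ is accepted in nondeterministic time $O((r+T)^b)$, where $b\geq1$. Given $\delta$, choose an integer $t>b(d+1)/(\beta\delta)$.

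On input $(r,T)$, the machine computes $r_0=2^{\lfloor(\log_2r)/t\rfloor}$, so that $r_0^t\leq r\leq2^tr_0^t$. It guesses $T_0\leq2C_1r_0^{d+1}$, and it accepts if it verifies that
\[
(r_0,T_0)\in\cL\qquad\text{and}\qquad(T_0/r_0^d)^t\leq(2C_1)^tT.
\]
If it accepts, then $r_0^\beta\leq C_1T_0/r_0^d$, and so $r^\beta\leq CT$. If $r^\beta\leq T$, then the guess $T_0=\lceil C_1r_0^\alpha\rceil$ succeeds. The time needed is $O(r_0^{b(d+1)})$ plus a polynomial in $\log T$, which is $O(T^\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{i3} and of $(1)\Rightarrow(2)$ in Theorem~\ref{i1}]
If $\alpha$ is not an integer, combine Lemma~\ref{power} with Theorem~\ref{i2}. If $\alpha\geq2$ is an integer, use Macura's square complexes. Their fundamental groups are one-ended, have divergence $r^\alpha$ \cite{Mac}, and contain a cyclic subgroup with lower relative divergence $r^\alpha$ \cite[Section 7]{Tr15}.
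\end{proof}

The implication $(2)\Rightarrow(3)$ is trivial, so one implication remains.

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem~\ref{i1}]
Let $X$ now be the universal cover of the given cube complex, and let $h$ generate $H$. In the $\CAT(0)$ metric, $h$ is a hyperbolic isometry. By quasi-isometry invariance we may compute $div(G,H)$ using an axis of $h$.

That $\alpha\geq2$ is well known, and we recall the argument. If the axis bounded a flat half-plane, we would have $\sigma^n_\rho(r)\leq nr$, which is impossible since $\alpha>1$. So by \cite[Theorem 5.4]{BF} there is $b>0$ such that the projection to the axis of any ball disjoint from it has diameter at most $b$. A path in the definition of $\sigma^3_\rho(r)$ has endpoints whose projections are at least $r$ apart. Cutting it into pieces of length $\rho r/2$ shows that its length is at least $(\rho r/2)(r/b-1)$. Hence $\alpha\geq2$.

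To show that $\alpha$ is certifiable, we use the $1$--skeleton of $X$ and the orbit $A=Hx_0$ of a vertex. There are $L\in(0,1]$ and $n_0\geq2$ such that $r^\alpha\preceq\sigma^{n_0}_1$ and $\sigma^n_L\preceq r^\alpha$ for all $n$. Extending the ends of a path along geodesics towards $A$ gives
\[
\sigma^{n_0}_1(r)\leq\sigma^{n_0+2}_L(r/L)+2r/L .
\]
Since $\alpha>1$, it follows that $\sigma^{n_0}_1(r)\asymp r^\alpha$. Let $\cL$ consist of the pairs $(r,T)$ with $\sigma^{n_0}_1(r)\leq T$, together with all pairs whose first entry is below a suitable constant. It remains to show that $\cL$ is in NP.

A certificate for $\sigma^{n_0}_1(r)\leq T$ is an edge path of length at most $T$ that stays at distance at least $r$ from $A$, and whose endpoints are at distance $r$ from $A$ and at least $n_0r$ apart. After translating by $H$, it starts at distance $r$ from $x_0$. So it is described by an edge path of length at most $r+T$ in the compact complex. Since $d(x_0,h^ix_0)\geq c\abs i$, the distance from a vertex $x$ to $A$ is the minimum of $d(x,h^ix_0)$ over $\abs i\leq Cd(x,x_0)$. Hence it suffices to compute the distance between the ends of an edge path in polynomial time.

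We do this one edge at a time. Let $I$ be a geodesic and $e$ an edge that starts at its end. The path $Ie$ fails to be geodesic exactly when $I$ crosses the hyperplane dual to $e$. By convexity of the carrier, this happens exactly when $e$ can be slid backwards along $I$, through consecutive squares, until it cancels an edge of $I$. In that case the opposite sides of these squares give a geodesic with the same endpoints as $Ie$. The test takes place in the compact complex and needs linear time.
\end{proof}

Our methods leave the following problems open.

\begin{ques}
Is there a $\CAT(0)$ group with $Div(G)\sim r^\alpha$ for some $2<\alpha<3$?
\end{ques}

\begin{ques}
For a $\CAT(0)$ group $G$ and an infinite cyclic subgroup $H$, can $div(G,H)$ be superpolynomial and subexponential? If $div(G,H)\sim r^\alpha$ with $\alpha>1$, must $\alpha$ be certifiable even when $G$ is not cubical?
\end{ques}

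\begin{thebibliography}{99}

\bibitem{BD} J.~Behrstock and C.~Dru\c{t}u, \emph{Divergence, thick groups, and short conjugators}, Illinois J. Math. 58 (2014), 939--980.

\bibitem{BF} M.~Bestvina and K.~Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009), 11--40.

\bibitem{BORS} J.-C.~Birget, A.~Yu.~Ol'shanskii, E.~Rips and M.~V.~Sapir, \emph{Isoperimetric functions of groups and computational complexity of the word problem}, Ann. of Math. 156 (2002), 467--518.

\bibitem{BT21} N.~Brady and H.~C.~Tran, \emph{Divergence of finitely presented groups}, Groups Geom. Dyn. 15 (2021); arXiv:2002.03653.

\bibitem{BT22} N.~Brady and H.~C.~Tran, \emph{Divergence of finitely presented subgroups of $\CAT(0)$ groups}, Pacific J. Math. 316 (2022), 1--52.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

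\bibitem{Che} V.~Chepoi, \emph{Graphs of some $\CAT(0)$ complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

\bibitem{DT} P.~Dani and A.~Thomas, \emph{Divergence in right-angled Coxeter groups}, Trans. Amer. Math. Soc. 367 (2015), 3549--3577.

\bibitem{Ger} S.~M.~Gersten, \emph{Quadratic divergence of geodesics in $\CAT(0)$ spaces}, Geom. Funct. Anal. 4 (1994), 37--51.

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{Hall} P.~Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954), 419--436.

\bibitem{Lev} I.~Levcovitz, \emph{Divergence of $\CAT(0)$ cube complexes and Coxeter groups}, Algebr. Geom. Topol. 18 (2018), 1633--1673.

\bibitem{Mac} N.~Macura, \emph{$\CAT(0)$ spaces with polynomial divergence of geodesics}, Geom. Dedicata 163 (2013), 361--378.

\bibitem{Mih} K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR 119 (1958), 1103--1105.

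\bibitem{Ols} A.~Yu.~Ol'shanskii, \emph{Distortion functions for subgroups}, in Geometric group theory down under, de Gruyter, 1999, 281--291.

\bibitem{Sag} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. (3) 71 (1995), 585--617.

\bibitem{SBR} M.~V.~Sapir, J.-C.~Birget and E.~Rips, \emph{Isoperimetric and isodiametric functions of groups}, Ann. of Math. 156 (2002), 345--466.

\bibitem{Tr15} H.~C.~Tran, \emph{Relative divergence of finitely generated groups}, Algebr. Geom. Topol. 15 (2015), 1717--1769. Numbering follows the June 2014 version, arXiv:1406.4232.

\bibitem{Tr16} H.~C.~Tran, \emph{Divergence of Morse geodesics}, Geom. Dedicata 180 (2016), 385--397.

\end{thebibliography}

\end{document}
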